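\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\Oh}{\mathcal{O}}

\title{A Short Proof of Constant Approximability for Guarding\\ Simple Polygons using Vertex or Edge Guards}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The art gallery problem asks for the fewest guards that together see a polygon. Ghosh conjectured in 1987 that, for vertex guards and edge guards in a simple polygon, the optimum can be approximated within a constant factor in polynomial time. In 2017, Bhattacharya, Ghosh and Pal announced the ratios 18, 18 and 27 for guarding the vertices, the boundary and the whole polygon. Their third algorithm has since been reported to be erroneous. We give a short, independent proof of the conjecture. One algorithm handles the three problems, for both kinds of guards, in $\Oh(n^3)$, $\Oh(n^4)$ and $\Oh(n^5)$ time respectively. Its ratio is 586, so we do not recover the announced constants.
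\end{abstract}

\section{Introduction}

\subsection{The art gallery problem with vertex and edge guards}

Let $P$ be a simple polygon with $n$ vertices, regarded as a closed region. Two points \emph{see} each other if the segment joining them lies in $P$. A \emph{vertex guard} is a vertex of $P$ and guards the points that see it. An \emph{edge guard} is a closed edge of $P$ and guards the points that see at least one of its points. With either kind, one wants the fewest guards for all vertices of $P$, for its boundary, or for all of $P$.

\subsection{Related hardness and approximation results}

Vertex guarding a simple polygon is NP-hard \cite{LL}, APX-hard \cite{ESW}, and W[1]-hard with respect to the number of guards \cite{BM}. Ghosh \cite{G87,G10} obtained the ratio $\Oh(\log n)$ for vertex and edge guards and conjectured that a constant is possible. King and Kirkpatrick \cite{KK} reached $\Oh(\log\log\OPT)$ for vertex guards. Polygons weakly visible from an edge were studied by Bhattacharya, Ghosh and Roy \cite{BGR}, and Ashur, Filtser and Katz \cite{AFK} gave a $(2+\varepsilon)$-approximation for them.

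Bhattacharya, Ghosh and Pal \cite{BGP} announced a proof of the conjecture. They state the ratios 18, 18 and 27 for the three problems above, with running times $\Oh(n^4)$, $\Oh(n^5)$ and $\Oh(n^5)$. Their argument partitions $P$ by link distance and analyses a greedy procedure through many cases. Ashur, Filtser and Katz \cite[Section 1]{AFK} accept the result for guarding vertices, but report that the algorithm for the whole polygon rests on a false claim about unguarded regions. They regard the conjecture as open. Section~\ref{conclude} describes a further difficulty, which already arises for guarding vertices.

\subsection{Our contributions}

We prove Ghosh's conjecture for all three problems and both kinds of guards, within the running times stated in \cite{BGP} and without using any result of that paper. \emph{We fall short of its statement in the value of the constant: we prove 586, not 18 or 27.}

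The proof treats interior and boundary points alike, and likewise vertex and edge guards. We cut $P$ along diagonals into \emph{rooms} and round a fractional solution in three steps.
\begin{enumerate}
\item A lemma about one diagonal lets us round at constant loss for points that see out of their own room but see only a few rooms.
\item For a partition into $r$ rooms, $\Oh(r\log r)$ extra guards ensure that every unguarded point sees only a few rooms. Doing this twice leaves independent subproblems of fractional value $\Oh(\log\log n)$.
\item In each subproblem we guess which of a few boundary intervals contain optimal guards. Once their endpoints are guards, step 1 applies again.
\end{enumerate}

The closest earlier method is that of King and Kirkpatrick \cite{KK}. They cut the boundary into arcs of equal weight and place extremal guards for each pair of arcs, so that an unguarded point sees at most four arcs; they then refine this hierarchically. Our Lemma~\ref{three} is a linear-size variant for points that see a fixed diagonal, and Lemmas~\ref{extreme} and~\ref{seven} are related to their tangent argument. Guards on shortest paths from the two ends of a chord appear in \cite{BGR,BGP}. Using a fractional solution as the weights follows \cite{ERS}, and splitting its constraints into a few parts follows the terrain algorithm of \cite{EMMS}. Balanced polygon cutting is due to Chazelle \cite{Ch}, and exhaustive search on very small pieces is familiar from Lipton and Tarjan \cite{LT}.

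\subsection{Organization of the paper}

Section~\ref{prelims} fixes the notation, and Section~\ref{partition} constructs the rooms. Section~\ref{single} treats one diagonal, and Section~\ref{placement} carries out the three steps. Sections~\ref{final} and~\ref{edge} state the results for vertex and edge guards. Section~\ref{conclude} contains some remarks.

\section{Preliminary definitions and notations}\label{prelims}

A point \emph{sees a set} if it sees at least one point of it. We write $[a,b]$ for the closed clockwise boundary arc from $a$ to $b$, and $SP(a,b)$ for the shortest path from $a$ to $b$ in $P$. Logarithms are binary. We use four standard facts about simple polygons (see \cite{G07} for background).

\begin{itemize}
\item[(F1)] Shortest paths are unique. Hence a shortest path through $w$ and $w'$ contains $SP(w,w')$. If both ends of a shortest path lie on one side of a diagonal, so does the path.
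\item[(F2)] If $a,b,c,d$ occur in this order around the boundary, then every path from $a$ to $c$ meets every path from $b$ to $d$. Consecutive points in such a list may coincide.
\item[(F3)] If $p$ sees $a$ and $b$, then it sees every point of $SP(a,b)$.
\item[(F4)] The boundary points not seen by $p$ form maximal open arcs, the \emph{hidden arcs} of $p$. One end of each hidden arc, its \emph{base}, is a vertex that lies on $SP(p,c)$ for every point $c$ of the arc.
\end{itemize}
The last two describe the pockets of the visibility polygon of $p$. Each pocket is cut off by a \emph{constructed edge} on a ray from $p$, and the base is the end nearer to $p$. A shortest path between visible points cannot enter a pocket, since it would have to leave through the same segment.

\begin{lemma}\label{pinch}
Let $a,a',w,b',b$ occur in this order around the boundary. If $w\in SP(a,b)$, then $w\in SP(a',b')$.
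\end{lemma}

\begin{proof}
By (F2), $SP(a',b')$ meets both $SP(a,w)$ and $SP(w,b)$. By (F1), it contains the part of $SP(a,b)$ between the two meeting points, and this part contains $w$.
\end{proof}

An \emph{instance} consists of $P$, a finite set $T\subset P$ of \emph{targets}, and a set $A(p)$ of vertices for each target $p$, such that
\begin{itemize}
\item[(A1)] every vertex seen by $p$ belongs to $A(p)$;
\item[(A2)] if $g\in A(p)$, then $p$ sees an edge incident to $g$.
\end{itemize}
A set of vertices \emph{guards} $p$ if it meets $A(p)$, and $\OPT$ is the least size of a set guarding all targets. For vertex guards, $A(p)$ is just the set of vertices seen by $p$. The slack in (A2) will accommodate edge guards.

A \emph{fractional cover} assigns nonnegative weights $x$ to the vertices so that $x(A(p))\ge1$ for every target $p$. The minimum total weight is at most $\OPT$. By the algorithm of Luby and Nisan \cite{LN}, a fractional cover of a set system with $m$ incidences, of weight at most $1.01$ times the minimum, can be found in $m\log^{\Oh(1)}m$ time.

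\section{Partitioning a simple polygon into rooms}\label{partition}

Fix a triangulation of $P$ and \emph{mark} some of its triangles. Deleting them from the dual tree leaves components, which form subpolygons called \emph{rooms}. A diagonal that is a side of a marked triangle is a \emph{door}. The marking is \emph{proper} if every room has at most two doors.

The vertices of marked triangles are \emph{corners}. They divide the boundary of $P$ into arcs called \emph{walls}. Any other vertex lies in exactly one room and is an \emph{inner vertex} of that room. The \emph{weight} of a room is the weight of its inner vertices.

The triangles around a vertex form a path in the dual tree. Consequently, each wall either lies in one room or is a side of a marked triangle, and the only corners in a room are the ends of its doors. In a room with two doors, each wall therefore runs from one door to the other.

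\begin{lemma}\label{rooms}
Given vertex weights of total $X$ and a number $L>0$, we can find a proper marking with at most $2X/L$ triangles in which every room has weight less than $L$.
\end{lemma}

\begin{proof}
Assign the weight of each vertex to one incident triangle. Root the dual tree and process it from the leaves upwards. Mark a triangle if, together with the descendants reachable from it through unmarked triangles, it carries weight at least $L$. These groups of triangles are disjoint, so at most $X/L$ triangles are marked. Every room now has weight less than $L$.

Next mark the lowest common ancestors of all pairs of marked triangles, which at most doubles their number. A room has at most one door towards the root. It also has at most one other door, since otherwise it would contain the lowest common ancestor of two marked triangles.
\end{proof}

\begin{lemma}\label{basic}
Suppose that $p$ sees no corner. Then $p$ lies in a unique room, and the following hold.
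\begin{itemize}
\item[(a)] The point $p$ sees at most two sides of any marked triangle.
\item[(b)] If $p$ sees a marked triangle, then it sees a door of every room that it sees. Otherwise it sees nothing outside its own room.
\end{itemize}
\end{lemma}

\begin{proof}
A point of a marked triangle sees its vertices, so $p$ lies in no marked triangle. Part (b) holds because a segment can enter or leave a room only through a door.

For (a), all segments from $p$ to a marked triangle enter it through the same side $e$. Suppose that $p$ sees the other two sides through points $q,q'\in e$. By (F3) it sees all of $qq'$. As a ray from $p$ sweeps over $qq'$, its exit point from the triangle moves continuously from one of these two sides to the other. So $p$ sees their common vertex, a contradiction.
\end{proof}

\section{Placement of guards for a single diagonal}\label{single}

Let $st$ be a diagonal, and let $Q$ be the subpolygon bounded by $[s,t]$ and $st$. Divide $[s,t]$ at some of its vertices into closed arcs called \emph{cells}. For a cell $J=[a,a']$, traverse $SP(s,a')$ from $s$ and let
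\[
u(J)=\text{its first point in }J,\qquad v(J)=\text{its last point in }[s,a].
\]
Symmetrically, let $u'(J)$ be the first point of $SP(t,a)$ in $J$, and $v'(J)$ its last point in $[a',t]$. These four points are vertices, because a shortest path that passes through an interior point of an edge runs along that edge. Let $H$ consist of these four vertices for every cell except the first and the last.

\begin{lemma}\label{extreme}
Let $J=[a,a']$ be a cell. Suppose that $p$ sees each of $st$, $[s,a]$ and $J$, and that it sees a point $b\in SP(s,a')$. If $b\in J$, then $p$ sees $u(J)$. If $b\in[s,a]$, then $p$ sees $v(J)$. The symmetric statements hold for $u'(J)$ and $v'(J)$.
\end{lemma}

\begin{proof}
By (F1) and (F3), the part of $SP(s,a')$ seen by $p$ is connected. So it suffices to find visible points of this path on both sides of the vertex in question, allowing equality. The point $b$ serves on one side. For the other side, choose a visible point $q\in st$ and apply (F2) in $Q$.

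If $b\in J$, take a visible point $z\in[s,a]$. The order is $q,s,z,u(J)$, so the visible path $SP(q,z)$ meets $SP(s,u(J))$. If $b\in[s,a]$, take a visible point $z\in J$. The order is $q,v(J),z,a'$, so $SP(q,z)$ meets $SP(v(J),a')$.
\end{proof}

\begin{lemma}\label{three}
A point $p\in P$ that sees $st$ but no vertex of $H\cup\{s,t\}$ sees at most three cells.
\end{lemma}

\begin{proof}
Suppose that $p$ sees at least four cells. Among all cells that it sees, in order from $s$, let $J=[a,a']$ be the second and $K=[c,c']$ the third. Then $p$ also sees $[s,a]$ and $[c',t]$. We use Lemma~\ref{extreme} to show that it sees a vertex of $H$.

\medskip\noindent\textbf{Case 1: $p\notin Q$.}
If $p$ sees $a'$, put $b=a'$. Otherwise let $b$ be the base of the hidden arc containing $a'$; the ends of this arc lie in $J$ and $K$. Either way, $b$ is a visible point of $J\cup K$ on $SP(p,a')$. The segment $pb$ meets $st$ in a point $q$, so $b\in SP(q,a')$. Apply Lemma~\ref{pinch} in $Q$. If $b\in J$, the order $q,s,b,a'$ gives $b\in SP(s,a')$, and $p$ sees $u(J)$. If $b\in K$, the order $a',c,b,t,q$ gives $b\in SP(t,c)$, and $p$ sees $u'(K)$.

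\medskip\noindent\textbf{Case 2: $p\in Q$.}
We work in the polygon $Q$. Let $b\in[s,a]$ and $b'\in[c',t]$ be the first and last points of $[s,t]$ seen by $p$. The hidden arc containing $s$ has one end at $b$ and the other in the interior of $st$. Its base is a vertex, so it is $b$. Thus $SP(p,s)$ begins with the segment $pb$. Likewise, $SP(p,t)$ begins with $pb'$.

By (F2), $SP(s,a')$ meets $pb\cup pb'$. If it meets $pb$, then it contains $b$ by (F1), and $p$ sees $v(J)$.

Otherwise it meets $pb'$ in a point $w$. We claim that $SP(t,a')$ also meets $pb'$. By (F2), it meets the path $SP(s,w)\cup wb'$. A meeting point on $wb'$ proves the claim. If it meets $SP(s,w)$ in a point $w'$, then it contains $SP(w',a')$ and hence $w$, which again proves the claim. Now (F1) gives $b'\in SP(t,a')$, and Lemma~\ref{pinch} gives $b'\in SP(t,c)$. So $p$ sees $v'(K)$.
\end{proof}

\section{Placement of guards in a partitioned polygon}\label{placement}

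\subsection{A special scenario: targets that use few rooms}

\begin{lemma}\label{round}
Given a proper marking, nonnegative vertex weights $x$ of total $X$, and an integer $d\ge1$, we can find at most $30dX$ vertices that, together with the corners, guard every target $p$ with the following properties: $p$ sees a marked triangle, $x(A(p))\ge1$, and the vertices of positive weight in $A(p)$ lie in at most $d$ rooms.
\end{lemma}

\begin{proof}
Put $\delta=1/(3d)$. Consider a room $R$ of weight $X_R$ and one of its doors $st$, labelled so that $R\subseteq Q$ in the notation of Section~\ref{single}. Walk along $[s,t]$, adding up the weights of the inner vertices of $R$. Whenever the sum reaches $\delta$, cut at the current vertex and reset the sum to zero. This makes $k\le X_R/\delta$ cuts, and the interior of each cell contains less than $\delta$ of the weight of $R$. Select the cut vertices and the set $H$, which are at most $5k\le15dX_R$ vertices. Over all rooms and their doors, we select at most $30dX$ vertices.

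Suppose that a target $p$ with the stated properties is unguarded. Then $A(p)$ contains no corner, so it contains inner vertices of some room $R$ with total weight at least $1/d=3\delta$. By (A2) and Lemma~\ref{basic}(b), $p$ sees a door of $R$. By (A1) and Lemma~\ref{three}, it sees at most three of the cells made for $R$ and this door. An inner vertex of $R$ in $A(p)$ is not a cut vertex, so by (A2) it is interior to one of these cells. These vertices therefore have total weight less than $3\delta$, a contradiction.
\end{proof}

\subsection{The general scenario: reduction to rooms of small weight}

\begin{lemma}\label{six}
Given a proper marking with $r\ge1$ triangles, we can find at most $27r\log(2r)$ vertices, including all corners, such that any point that sees a marked triangle but none of these vertices sees at most six walls.
\end{lemma}

\begin{proof}
Join two marked triangles if they share a door or border the same room. Since the marking is proper, this gives a tree. Let $\Delta$ be its centroid. Removing $\Delta$ leaves at most three subpolygons, each with at most half of the marked triangles. For each of them, select the set $H$ of Section~\ref{single}, taking its side of $\Delta$ as $st$ and dividing the rest of its boundary at the corners. Then recurse in each subpolygon that contains a marked triangle.

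There are at most $\log(2r)$ levels. Every cell is one of the at most $3r$ walls or one of the at most $3r$ doors, and each of these is a cell at most once per level. Including the corners, we select at most $24r\log(2r)+3r$ vertices.

Let $p$ be as in the statement, and let $\Delta$ be a marked triangle of least recursion depth seen by $p$. The polygon in which $\Delta$ was chosen is cut off by sides of triangles of smaller depth. It therefore contains everything that $p$ sees. By Lemma~\ref{basic}(a), $p$ sees at most two sides of $\Delta$. Every wall seen by $p$ is one of these sides or lies in the subpolygon behind one of them. By Lemma~\ref{three}, each side accounts for at most three walls.
\end{proof}

\begin{lemma}\label{reduce}
Given a fractional cover of weight $X\ge1$, we can place at most $181X$ guards and divide the unguarded targets among instances on distinct rooms. Each new instance has a fractional cover of weight less than $54\log(2X)$. These weights sum to at most $X$, and the optima of the new instances sum to at most $\OPT$.
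\end{lemma}

\begin{proof}
Apply Lemma~\ref{rooms} with $L=54\log(2X)$. If nothing is marked, keep the instance as it is. Otherwise $r\le2X/L\le X$ triangles are marked. Place guards at the vertices of Lemma~\ref{six}, of which there are at most $27r\log(2r)\le X$. Add the at most $180X$ vertices of Lemma~\ref{round} for $d=6$.

If an unguarded target $p$ saw a marked triangle, it would see at most six walls. By (A2), $A(p)$ would lie in at most six rooms, contrary to Lemma~\ref{round}. So an unguarded target $p$ sees nothing outside its own room $R$, and $A(p)$ consists of inner vertices of $R$.

The unguarded targets in $R$, with the same sets $A(p)$, thus form an instance on $R$. Restricting the fractional cover, or an optimal guard set, to the inner vertices of $R$ gives a solution of the same kind for this instance. Different rooms have no inner vertex in common, which gives the two sums.
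\end{proof}

\subsection{Guarding a polygon of small weight}

For the remaining instances we replace Lemma~\ref{six} by an exhaustive search. Fix a proper marking with $r\ge1$ triangles. For every wall $W=[a,a']$ and every corner $c$, take the first point of $W$ on $SP(c,a')$ and the first point of $W$ on $SP(c,a)$. The resulting set $N$ has $\Oh(r^2)$ vertices and contains all corners. By Lemma~\ref{pinch},
\begin{equation}\label{hull}
N\cap W\subseteq SP(a,a')\qquad\text{for every wall }W=[a,a'].
\end{equation}
The vertices of $N$ divide the boundary into closed arcs called \emph{intervals}.

\begin{lemma}\label{seven}
Suppose that $p$ sees no corner. In all but at most seven rooms, $p$ sees an endpoint of every interval that it sees.
\end{lemma}

\begin{proof}
Suppose that $p$ sees a point $z$ of an interval $I$ in a wall $W$, and also a point $w\in N\cap W$. Some endpoint of $I$ lies between $z$ and $w$ along $W$. By \eqref{hull} and Lemma~\ref{pinch}, this endpoint lies on $SP(z,w)$, so it is visible by (F3). It therefore suffices to show that, in all but seven rooms, every wall seen by $p$ contains a visible point of $N$.

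The first exception is the room containing $p$. Let $st$ be one of its at most two doors, and let $Q$, bounded by $[s,t]$ and $st$, be the subpolygon behind it. We need only three exceptions in $Q$. A room has at most two doors, and $p$ sees at most two sides of a marked triangle. Hence the rooms and marked triangles of $Q$ seen by $p$ form a single chain starting at $st$. In particular, $p$ sees two doors of each room in this chain, except possibly the last. The exceptions are this last room and the rooms, if any, of the first and last walls of $[s,t]$ seen by $p$.

Let $W=[a,a']$ be a wall seen by $p$ in any other room of $Q$. Let $e$ be the door of this room farther from $p$. One end of $W$ lies on $e$, and by symmetry we may assume that it is $a'$. Extending a line of sight through $e$, we find a visible boundary point strictly behind $e$. So the hidden arc containing the corner $a'$ has one end $b$ in $W$ and its other end strictly behind $e$. By (F1), $SP(p,a')$ does not go behind $e$, so the base of the arc is $b$.

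Exactly as in Case~1 of Lemma~\ref{three}, it follows that $b\in SP(s,a')$. Since $W$ is not the first wall seen, $p$ sees $[s,a]$. By Lemma~\ref{extreme}, $p$ sees the first point of $W$ on $SP(s,a')$, and this point belongs to $N$.
\end{proof}

\begin{lemma}\label{small}
Given a fractional cover of weight $X\ge1$, we can guard all targets with at most $6X+214.1\,\OPT$ vertices by computing and rounding $2^{\Oh(X^2)}$ fractional covers.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{rooms} with $L=1$. There are at most $6X$ corners and $\Oh(X^2)$ intervals. Every target $p$ not guarded by the corners sees a marked triangle. Otherwise $A(p)$ would consist of inner vertices of one room and would have weight less than 1.

Try every set $\mathcal I$ of intervals. Let $Y$ consist of the corners and the endpoints of the intervals in $\mathcal I$, and let $C$ consist of the vertices interior to these intervals. For the targets not guarded by $Y$, compute a fractional cover supported on $C$, of weight $X'$ at most $1.01$ times the minimum. Discard $\mathcal I$ if there is no such cover.

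Let $p$ be one of these targets. By (A1) and (A2), each vertex of $A(p)\cap C$ lies in an interval that $p$ sees without seeing either endpoint. By Lemma~\ref{seven}, these vertices lie in at most seven rooms. So Lemma~\ref{round}, with $d=7$, extends $Y$ to a guard set for all targets using at most $210X'$ further vertices.

Return the smallest guard set found. To bound its size, let $\mathcal I$ consist of one interval containing each vertex of an optimal solution. Then $|Y|\le6X+2\,\OPT$. Every optimal guard lies in $Y\cup C$, so those in $C$ guard all targets not guarded by $Y$. Hence $X'\le1.01\,\OPT$, and the size is at most $6X+(2+212.1)\OPT$.
\end{proof}

\section{Final results}\label{final}

The complete algorithm is as follows. Instances without targets are dropped, so every fractional cover passed on has weight at least 1.
\begin{enumerate}
\item Triangulate $P$ and compute a fractional cover of weight $X\le1.01\,\OPT$.
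\item Apply Lemma~\ref{reduce}, and apply it once more to each resulting instance.
\item Apply Lemma~\ref{small} to each remaining instance, and return all guards placed.
\end{enumerate}

\begin{theorem}\label{main}
For every instance with $|T|\le n^{\Oh(1)}$, the algorithm guards all targets with at most $586\,\OPT$ vertices in $n^{1+o(1)}(n+|T|)$ time.
\end{theorem}

\begin{proof}
At each stage the weights of the instances sum to at most $X$, and their optima sum to at most $\OPT$. The number of guards is therefore at most
\[
181X+181X+6X+214.1\,\OPT\le(368\cdot1.01+214.1)\,\OPT\le586\,\OPT.
\]

At each stage the polygons are unions of disjoint sets of triangles, so they have $\Oh(n)$ vertices in total. Their target sets are also disjoint. The only geometric operation after triangulating is finding a shortest path between two vertices, which takes linear time \cite{GHLST}. Steps 1 and 2 thus take $n(n+|T|)\log^{\Oh(1)}n$ time, and so does one trial of Lemma~\ref{small} in all instances together. Since $X\le1.01n$, every instance in step 3 has weight $\Oh(\log\log n)$. It therefore needs $2^{\Oh((\log\log n)^2)}=n^{o(1)}$ trials.
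\end{proof}

\begin{theorem}\label{vertex}
For a simple polygon with $n$ vertices, a set of vertex guards of size at most $586$ times the optimum can be computed in $\Oh(n^3)$ time for guarding all vertices, in $\Oh(n^4)$ time for guarding the boundary, and in $\Oh(n^5)$ time for guarding the whole polygon.
\end{theorem}

\begin{proof}
For the first problem, the targets are the vertices. For the others we use the usual discretization \cite{BLM,G10}. The visibility polygons of the vertices have $\Oh(n^2)$ constructed edges in total. Their endpoints and the vertices divide the boundary into $\Oh(n^2)$ open pieces. A segment in $P$ crosses at most two constructed edges of one visibility polygon, because it cannot leave a pocket that it has entered. So the constructed edges divide $P$ into $\Oh(n^3)$ open faces.

Take one target in each piece, or in each face. A vertex that sees this target sees its whole piece or face, and also the closure, since visibility polygons are closed. Guarding the targets is therefore equivalent to the original problem. Let $A(p)$ be the set of vertices seen by $p$. All these sets can be found in $\Oh(n^2|T|)$ time, and Theorem~\ref{main} applies.
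\end{proof}

\section{Guarding with edge guards}\label{edge}

\begin{theorem}
Theorem~\ref{vertex} also holds for edge guards, with the same ratio and running times.
\end{theorem}

\begin{proof}
Represent each edge by its first vertex in clockwise order, and let $A(p)$ consist of the representatives of the edges seen by $p$. Then (A1) and (A2) hold, and the sets of vertices guarding $p$ correspond exactly to the sets of edges guarding $p$. Discretize as above, using the regions weakly visible from the $n$ edges. These regions are also closed, and each has $\Oh(n)$ constructed edges that cut off disjoint pockets \cite{G07,GHLST}. The bounds on $|T|$ are unchanged, and Theorem~\ref{main} applies.
\end{proof}

\section{Concluding remarks}\label{conclude}

We have not optimized the ratio 586, but we do not see how to bring this method down to 18 or 27. The constants hidden in the exhaustive search are also far too large for practical use.

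We close by explaining why we have not relied on \cite{BGP} even for guarding vertices. Nothing above depends on this remark. That paper analyses its greedy procedure for one chord and then, in its Section~6, applies it to several constructed edges at once. The procedure selects the unguarded vertex $z$ whose last visible boundary point comes first, and considers the unguarded vertices that share a visible vertex with $z$. Unless one vertex sees them all, it places a guard at the last vertex seen by $z$ and divides those still unguarded into two classes. For a class with no common visible vertex, it takes the first vertex seen by $z$ after which some member of the class drops out of sight. Its other guards lie in the pocket of $z$.

Now let $y$ be the origin. For $1\le i\le m$, take points $z_i,f_i,w_i,l_i$ on the line of slope $i$ through $y$, with abscissae $3(i-m)-3$, $3(i-m)-2$, $3(i-m)-1$ and $i$. Let $y'$ lie far to the right on the line of slope $m+1$ through $y$, and let $z_i'$ lie on the line $y'w_i$, just left of $w_i$. Build a floor of thin peaks with tips $f_i,w_i,l_i,y,y'$. Put each $z_i$ and $z_i'$ at the end of a narrow notch near the top of a peak of its own, aimed at $y$ and $y'$ respectively. Close the polygon with a high apex that sees everything except the notches.

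Outside their notches, $z_i$ sees only the vertices $f_i,w_i,y,l_i$, and $z_i'$ sees only $w_i,y'$. The apex, $y$ and $y'$ guard all vertices. As we read the procedure, when started from the apex it selects $z_i$ in round $i<m$. It finds the single class $\{z_i',z_{i+1},\dots,z_m\}$, which has no common visible vertex, and places guards at $w_i$ and $l_i$. It thus uses $\Omega(m)$ guards. For this reason, and because of the error reported in \cite{AFK}, we regard the ratios 18 and 27 as open.

\end{document}
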